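\documentclass[12pt]{amsart}

\usepackage[leqno]{amsmath}
\usepackage{amsthm,amssymb,hyperref}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DR}{DR}

\newcommand*{\C}{\mathbb{C}}
\newcommand*{\vv}{\mathbf{v}}
\newcommand*{\uu}{\mathbf{u}}
\newcommand*{\ba}{\mathbf{a}}
\newcommand*{\bb}{\mathbf{b}}
\newcommand*{\dd}{\mathbf{d}}
\newcommand*{\ee}{\mathbf{e}}
\newcommand*{\pp}{\mathbf{p}}
\newcommand*{\g}{\mathfrak{g}}
\newcommand*{\fp}{\mathfrak{p}}
\newcommand*{\fh}{\mathfrak{h}}
\newcommand*{\cR}{\mathcal{R}}
\newcommand*{\cM}{\mathcal{M}}
\newcommand*{\cO}{\mathcal{O}}
\newcommand*{\cF}{\mathcal{F}}
\newcommand*{\cT}{\mathcal{T}}
\newcommand*{\git}{/\!\!/}

\newtheorem{innercustomthm}{Theorem}
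\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}

\theoremstyle{plain}
  \newtheorem{proposition}[subsection]{Proposition}
  \newtheorem{lemma}[subsection]{Lemma}
  \newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
  \newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
  \newtheorem{remark}[subsection]{Remark}

\numberwithin{equation}{section}

\title{On the Reducedness of Moment Map Fibers for Quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zhou proved that a quiver scheme is reduced when the moment map is flat. We study reducedness before the quotient is taken. For a flat moment map, we show that the semistable part of a fiber is reduced if and only if the general polystable representation is multiplicity-free. This determines exactly when a conjecture of Gan and Ginzburg holds. Without flatness, we show that the semistable part is reduced and Cohen--Macaulay if the dimension vector is dominant, if the parameters are generic, or if it is irreducible. For every quiver and every dimension vector, we deduce that a fiber becomes reduced after dividing only by the special linear groups at the loop-free vertices.
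\end{abstract}

\maketitle

\section{Introduction}

The fibers of quiver moment maps underlie several constructions in geometric representation theory. They parametrize modules over deformed preprojective algebras \cite{CBH}, their nilpotent loci carry the semicanonical basis \cite{Lu}, and their GIT quotients are Nakajima's quiver varieties. A fiber is cut out by explicit quadratic equations. This paper asks when those equations generate a radical ideal.

We work over $\C$ and follow the notation of \cite{Zh}. Let $Q$ be a finite quiver, with loops and multiple arrows allowed, and let $\vv\in\mathbb N^{Q_0}$. In terms of the Cartan matrix $C_Q$, put
\[
(\ba,\bb)=\ba\cdot C_Q\bb,\qquad \pp(\ba)=1-\tfrac12(\ba,\ba).
\]
The group $\GL(\vv)=\prod_i\GL(\vv_i)$ acts through $G(\vv)=\GL(\vv)/\C^\times$ on the space $R(Q,\vv)$ of representations. The moment map is
\[
\mu:T^*R(Q,\vv)\longrightarrow \g(\vv)^*,\qquad \mu(x)=\sum_{a\in Q_1}[x_a,x_{a^*}],
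\]
where $\g(\vv)^*$ is identified with the elements of $\mathfrak{gl}(\vv)$ of total trace zero. Fix $\lambda\in\C^{Q_0}$ and $\theta\in\mathbb Q^{Q_0}$ with $\lambda\cdot\vv=\theta\cdot\vv=0$.

\begin{definition}
The \emph{representation scheme} is the $\theta$-semistable open part of the scheme-theoretic fiber, and the \emph{quiver scheme} is its quotient:
\[
\cR^\theta_\lambda(Q,\vv)=\mu^{-1}(\lambda)^{\theta\text{-ss}},\qquad
\cM^\theta_\lambda(Q,\vv)=\cR^\theta_\lambda(Q,\vv)\git G(\vv).
\]
We abbreviate them to $\cR$ and $\cM$. A point of $\cM$ is the class of a polystable module $x=\bigoplus_t x_t^{\oplus k_t}$ over the deformed preprojective algebra $\Pi^\lambda$, where the $x_t$ are stable and pairwise non-isomorphic. We call $x$ \emph{multiplicity-free} if every $k_t$ equals $1$.
\end{definition}

The main theorem of Zhou \cite[Theorem A]{Zh} states that $\cM$ is reduced if $\mu$ is flat along $\cR$. It controls the invariant functions only. For modules of covariants, or for the moduli stack $[\cR/G(\vv)]$, one needs the stronger statement that $\cR$ is reduced.

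Crawley-Boevey \cite[Theorem 1.2]{CB1} proved that $\mu^{-1}(\lambda)$ is reduced if it contains a simple module. Gan and Ginzburg \cite{GG} proved reducedness for the framed Jordan quiver, and conjectured it for every fiber along which $\mu$ is flat \cite[\S3.1]{GG}. Zhou \cite[Proposition 3.3]{Zh} confirmed this for $\mu^{-1}(0)$ when $Q$ has two vertices and $\vv_1=1$. However, the zero fiber for the highest root of $D_4$, examined by Bertsch and Gammelgaard \cite[\S3.1]{BG}, is not reduced. Our first theorem gives the complete answer under Zhou's hypothesis.

\begin{customthm}{A}\label{thm:A}
Suppose that $\mu$ is flat along $\cR^\theta_\lambda(Q,\vv)$. The following are equivalent.
\begin{enumerate}
\item The scheme $\cR^\theta_\lambda(Q,\vv)$ is reduced.
\item The multiplicity-free modules are dense in $\cM^\theta_\lambda(Q,\vv)$.
\item Every polystable module $\bigoplus_t x_t^{\oplus k_t}$ of dimension $\vv$ with $\sum_t\pp(\dim x_t)=\pp(\vv)$ is multiplicity-free.
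\end{enumerate}
\end{customthm}

In all these results $\cR$ is a local complete intersection. The second theorem does not assume flatness. Call $\vv$ \emph{dominant} if $(\vv,\ee_i)\le0$ for every $i$. Call $(\theta,\lambda)$ \emph{generic} if every $0<\ba<\vv$ with $\theta\cdot\ba=\lambda\cdot\ba=0$ is proportional to $\vv$.

\begin{customthm}{B}\label{thm:B}
The scheme $\cR^\theta_\lambda(Q,\vv)$ is reduced and Cohen--Macaulay in each of the following cases:
\begin{enumerate}
\item $\vv$ is dominant, and $(\theta,\lambda)$ is arbitrary;
\item $(\theta,\lambda)$ is generic, and $\vv$ is arbitrary;
\item $\cR^\theta_\lambda(Q,\vv)$ is irreducible.
\end{enumerate}
\end{customthm}

The essential case is $\vv=n\delta$ for an extended Dynkin quiver. There the dimension of the fiber exceeds the expected one by $n-1$. By the McKay correspondence, $\mu^{-1}(0)$ is then the scheme of $\C[x,y]\rtimes\Gamma$-module structures on $(\C\Gamma)^n$, for a finite subgroup $\Gamma\subset\SL_2$. For trivial $\Gamma$ it is the commuting scheme.

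The third theorem has no hypothesis. It limits where the nilpotents detected by Theorem \ref{thm:A} can lie.

\begin{customthm}{C}\label{thm:C}
Let $J$ be the set of loop-free vertices of $Q$. For all $\vv$ and $\lambda$, the ring
\[
\C[\mu^{-1}(\lambda)]^{\prod_{j\in J}\SL(\vv_j)}
\]
is reduced. In particular, no nonzero semi-invariant of $\GL(\vv)$ on $\mu^{-1}(\lambda)$ is nilpotent.
\end{customthm}

Since $\cM$ is the Proj of a ring of semi-invariants, Theorem \ref{thm:C} contains Zhou's theorem, with the flatness assumption removed.

\begin{remark}
We do not obtain a criterion for the reducedness of $\cR$ outside the range of Theorems \ref{thm:A} and \ref{thm:B}. The examples in \ref{sub:examples} show that, without flatness, neither of conditions (1) and (2) of Theorem \ref{thm:A} implies the other. They also show that Theorem \ref{thm:C} can fail if one vertex is left out of $J$.
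\end{remark}

\begin{remark}
Our treatment of $n\delta$ is modeled on Ginzburg's work on the isospectral commuting variety \cite{Gi}, which applies Saito's theory to a Koszul complex on a space of flags. For the Jordan quiver, the vanishing in Proposition \ref{prop:vanishing} is his theorem. For the other quivers the relevant morphism is not proper, and we compensate with an integrability estimate. A trace argument then carries the result over to the fiber itself. The use of a simple algebra to exclude torsion goes back to Levasseur and Stafford \cite{LS}.
\end{remark}

Section \ref{sec:prelim} collects facts on flatness, slices and reflections, and reduces Theorem \ref{thm:C} to Theorem \ref{thm:B}. Sections \ref{sec:A} and \ref{sec:B} prove Theorems \ref{thm:A} and \ref{thm:B}. Section \ref{sec:Dynkin} makes the criterion explicit for framed Dynkin quivers and gives the examples.

\section{Preliminaries on Representation Schemes}\label{sec:prelim}

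Reversing an arrow does not change $\cR$ up to isomorphism, so we choose orientations freely. The Jordan quiver counts as extended Dynkin, with $\delta=1$. For finite-dimensional $\Pi^\lambda$-modules we have \cite{CBK}
\begin{equation}\label{eq:ext}
\dim\Ext^1(x,y)=\dim\Hom(x,y)+\dim\Hom(y,x)-(\dim x,\dim y).
\end{equation}

\subsection{Flatness and dominance}
By \cite[Theorem 1.1]{CB1}, $\mu$ is flat if and only if
\begin{equation}\label{eq:flat}
\pp(\vv)\ge\pp(\vv^{(1)})+\dots+\pp(\vv^{(r)})
\end{equation}
whenever $\vv$ is the sum of the nonzero vectors $\vv^{(t)}\in\mathbb N^{Q_0}$. We then call $\vv$ \emph{flat}. The next lemma is known \cite{Ka,Su}, and we include the short proof.

\begin{lemma}\label{lem:flat}
\begin{enumerate}
\item The vector $\vv$ is flat if and only if $(\ba,\vv-\ba)<0$ for all $0<\ba<\vv$.
\item If $\vv$ is dominant with connected support, then either $\vv$ is flat, or its support is extended Dynkin and $\vv=n\delta$ with $n\ge2$.
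\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\pp(\ba+\bb)=\pp(\ba)+\pp(\bb)-1-(\ba,\bb)$, so the condition is \eqref{eq:flat} for $r=2$. If it holds, then any decomposition with $r\ge2$ has $(\vv^{(1)},\vv^{(t)})<0$ for some $t>1$. Merging these two terms does not decrease the right side of \eqref{eq:flat}, and we conclude by induction on $r$.

(2) On the support of $\vv$, write $\ba_i=s_i\vv_i$. Then
\[
(\ba,\vv-\ba)=\sum_i s_i(1-s_i)\vv_i(\vv,\ee_i)+\frac12\sum_{i\ne j}(\ee_i,\ee_j)\vv_i\vv_j(s_i-s_j)^2 .
\]
No term is positive. If the sum is zero, the $s_i$ all equal one number in $(0,1)$, and $(\vv,\ee_i)=0$ on the support. This is the second alternative.
\end{proof}

\subsection{Local quivers}
Let $x=\bigoplus_t x_t^{\oplus k_t}\in\cR$ be polystable, and put $\beta_t=\dim x_t$. The \emph{type} of $x$ is the unordered list of pairs $(k_t,\beta_t)$. It carries the same information as the conjugacy class of the stabilizer of $x$.

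The \emph{local quiver} $\hat Q$ has one vertex for each $t$, with $\pp(\beta_t)$ loops at $t$ and $-(\beta_s,\beta_t)$ arrows between distinct vertices $s$ and $t$. Its dimension vector is $\hat\vv=(k_t)$, and its moment map is denoted by $\hat\mu$. Thus
\begin{equation}\label{eq:local}
(\hat\vv,\hat\ee_t)=(\vv,\beta_t),\qquad \pp(\hat\vv)=\pp(\vv).
\end{equation}
The following slice theorem is due to Crawley-Boevey \cite[\S4]{CB2} and Bellamy and Schedler \cite[\S3]{BS}. See \cite[Lemma 2.4]{Zh} for the scheme-theoretic form and the last assertion.

\begin{lemma}\label{lem:slice}
The stabilizer of $x$ is $G(\hat\vv)$. The pointed $G(\vv)$-schemes
\[
(\cR,x)\quad\text{and}\quad\bigl(G(\vv)\times^{G(\hat\vv)}\hat\mu^{-1}(0),[1,0]\bigr)
\]
have a common strongly \'etale neighborhood. If $\mu$ is flat at $x$, then $\hat\mu$ is flat.
\end{lemma}

The non-reduced locus of $\cR$ is closed and invariant. If it meets the fiber of $\cR\to\cM$ through $x$, it therefore contains $x$. Since $\hat\mu^{-1}(0)$ is a cone, $\cR$ is reduced along this fiber if and only if $\hat\mu^{-1}(0)$ is reduced. The same holds for the Cohen--Macaulay property.

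Let $\cR_\tau$ be the preimage in $\cR$ of the points of type $\tau=(k_t,\beta_t)_t$. Then
\begin{equation}\label{eq:dim}
\dim\cR_\tau\le\vv\cdot\vv-1+\pp(\vv)+\sum_t\pp(\beta_t).
\end{equation}
For $\theta=0$ this is \cite[Corollary 6.4]{CB2}. For general $\theta$, apply that case to the type $(k_t,\hat\ee_t)_t$ on $\hat Q$ and use Lemma \ref{lem:slice}.

\subsection{Reflections of semi-invariants}
We need a version of the reflection construction \cite{Ma} for coordinate rings. Let $W$ be a vector space of dimension $w$, and let $c\in\C$. Let $E^c_n$ be the coordinate ring of the scheme
\[
\{\alpha:\C^n\to W,\ \beta:W\to\C^n \mid \beta\alpha=c\}.
\]
It is an algebra over $\C[\End W]$ through $X=\alpha\beta$. Let $E^c_n[k]$ be the space of functions $\phi$ with $\phi(\alpha g,g^{-1}\beta)=\det(g)^k\phi(\alpha,\beta)$ for all $g\in\GL_n$.

\begin{lemma}\label{lem:reflection}
\begin{enumerate}
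\item If $w<2n$, then $E^0_n[0]=E^0_{n-1}[0]$ as quotients of $\C[\End W]$.
\item If $(c,k)\ne(0,0)$ and $n>w$, then $E^c_n[k]=0$.
\item If $(c,k)\ne(0,0)$ and $n\le w$, there are isomorphisms
\[
E^c_n[mk]\cong E^{-c}_{w-n}[-mk]\qquad(m\ge1)
\]
compatible with products. They carry the action of $X$ to that of $X+c$, and they are $\GL(W)$-equivariant up to a power of the determinant.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $E^c_n$ is reduced. Indeed, the scheme is smooth or empty for $c\ne0$, and it is a variety of complexes for $c=0$ \cite{DS}. By the first fundamental theorem for $\SL_n$, the $\C[\End W]$-module $E^c_n[k]$ is generated by the products of $|k|$ minors of size $n$. These are minors of $\alpha$ if $k\ge0$, and of $\beta$ if $k\le0$. Part (2) follows.

Also, $E^0_n[0]$ is the reduced coordinate ring of $\{X: X^2=0,\ \operatorname{rk}X\le n\}$. A square-zero operator on $W$ has rank at most $w/2$, which gives (1).

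Statement (3) is symmetric in its two sides, so assume $k\ge0$. An element of $E^c_n[mk]$ vanishes wherever $\alpha$ is not injective. A point with injective $\alpha$ gives a pair $(X,p)$, where $p=\Lambda^n\alpha\in\Lambda^nW$. The pairs that occur are those for which $p$ is a Pl\"ucker vector of an $n$-dimensional subspace $U$ with
\[
XW\subset U\subset\ker(X-c).
\]
So $E^c_n[mk]$ consists of the polynomials in $(X,p)$ of degree $mk$ in $p$, restricted to this set of pairs.

On the other side, take a point $(\alpha',\beta')$ with $\beta'$ surjective, and put
\[
X=\alpha'\beta'+c,\qquad p=\Lambda^{w-n}\beta'\in\Lambda^{w-n}W^*=\Lambda^nW\otimes\det W^*.
\]
This gives the same set of pairs, with $U=\ker\beta'$. Hence $E^{-c}_{w-n}[-mk]$ has the same description.
\end{proof}

\begin{proposition}\label{prop:BC}
Theorem \ref{thm:C} follows from Theorem \ref{thm:B}.
\end{proposition}

\begin{proof}
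The nilradical of the invariant ring is spanned by semi-invariants of $\prod_{j\in J}\GL(\vv_j)$. We show that a nilpotent semi-invariant $\phi$ is zero. We use induction on $|\vv|=\sum_i\vv_i$, for all $\lambda\in\C^{Q_0}$ at once; the fiber is empty if $\lambda\cdot\vv\ne0$. For dominant $\vv$, apply Theorem \ref{thm:B} with $\theta=0$.

Otherwise choose $i$ with $(\vv,\ee_i)>0$. Then $i\in J$. Orient the arrows at $i$ away from $i$, and put $W=\bigoplus_{a:i\to j}\C^{\vv_j}$ and $n=\vv_i$. We have $w<2n$ and
\[
\C[\mu^{-1}(\lambda)]=E^c_n\otimes_{\C[\End W]}B,\qquad c=-\lambda_i.
\]
Here $B$ is generated by the entries of $X$ and of the remaining arrows, subject to the relations at the vertices other than $i$. For some $k$, we have $\phi^m\in E^c_n[mk]\otimes_{\C[\End W]}B$ for all $m\ge1$.

Replacing $X$ by $X+c$ in the relations of $B$ only changes the scalars $\lambda_j$. By Lemma \ref{lem:reflection}, either $\phi=0$, or $\phi$ and its powers are identified with a semi-invariant and its powers on a fiber where $\vv_i$ is replaced by $n-1$ or $w-n$. Both numbers are less than $n$, so $\phi=0$ by induction.
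\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

Call a dimension vector \emph{thin} if all its entries are at most $1$.

\subsection{Case of a zero-dimensional quotient}
The proof reduces to the following situation.

\begin{lemma}\label{lem:zero}
Let $Q$ have no loops, and let $\uu$ be flat with $\pp(\uu)=0$.
\begin{enumerate}
\item Every module in $\Lambda=\mu^{-1}(0)$ is nilpotent.
\item The scheme $\Lambda$ is reduced if and only if $\uu$ is thin.
\item If $(\uu,\ee_i)\le0$ whenever $\uu_i\ge2$, then $\uu$ is thin.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $Q$ is the support of $\uu$. It is connected by Lemma \ref{lem:flat}(1).

(1) A simple module $y$ with $\dim y\le\uu$ has $\pp(\dim y)\le0$ by \eqref{eq:flat}. Hence $\Ext^1(y,y)=0$, and the orbit of $y$ is both open and closed. Scaling the arrows shows that this orbit contains $0$. So $y$ is one of the vertex simple modules $S_i$.

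(2) If $\uu$ is thin, then $\pp(\uu)=0$ says that $Q$ is a tree. Working inward from the leaves, we see that the ideal of $\Lambda$ is generated by the monomials $x_ax_{a^*}$. It is therefore radical.

Suppose that $\uu_i\ge2$. Let $\mathfrak n$ be the positive part of the Kac--Moody algebra of $Q$. Lusztig realizes $U(\mathfrak n)_{\uu}$ by constructible functions on the variety of nilpotent modules, which here is $\Lambda$. A monomial in the Chevalley generators $e_j$ sends a module to the Euler characteristic of its variety of composition series of the corresponding type. By \cite[Theorem 2.7]{Lu}, a nonzero element of $U(\mathfrak n)_{\uu}$ has nonzero generic value on some irreducible component.

Apply this to a monomial $e_i\cdots e_i$ of weight $\uu$ which begins and ends with $e_i$. It is nonzero because $U(\mathfrak n)$ is a domain. We obtain a component whose general point $y$ has $S_i$ both as a submodule and as a quotient. The composite $y\to S_i\to y$ is a non-scalar endomorphism. The cokernel of $d\mu_y$ is dual to $\End(y)/\C$, so flatness gives
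\[
\dim T_y\Lambda=\dim\Lambda+\dim\End(y)-1>\dim\Lambda .
\]
Thus $\Lambda$ is not reduced along this component.

(3) We use induction on $|\uu|$, and may assume $|\uu|>1$. Since $(\uu,\uu)=2$, some vertex $t$ has $(\uu,\ee_t)>0$. By hypothesis $\uu_t=1$. As $Q$ is connected, $t$ is a leaf, joined by one arrow to a vertex $s$ with $\uu_s=1$.

Put $\uu'=\uu-\ee_t$. Then $(\uu',\uu')=2$, and $(\uu',\ee_i)=(\uu,\ee_i)$ whenever $\uu_i\ge2$. If $\uu'=\ba+\bb$ with $\ba_s=1$ and $\bb>0$, then $(\ba,\bb)=(\ba+\ee_t,\bb)<0$. So $\uu'$ is flat. By induction it is thin, and hence so is $\uu$.
\end{proof}

\subsection{General flat case}
Assume that $\mu$ is flat along $\cR$. Then $\cR$ is a local complete intersection of pure dimension $\vv\cdot\vv-1+2\pp(\vv)$.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Call a polystable module $x$ of type $(k_t,\beta_t)_t$ \emph{maximal} if $\sum_t\pp(\beta_t)=\pp(\vv)$. For every polystable $x$ the map $\hat\mu$ is flat, so \eqref{eq:flat} and \eqref{eq:local} give
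\begin{equation}\label{eq:chain}
\pp(\vv)\ge\sum_tk_t\pp(\beta_t)\ge\sum_t\pp(\beta_t).
\end{equation}
By \eqref{eq:dim}, the general point of every component of $\cR$ lies over a maximal module. In particular, maximal modules are dense in $\cM$.

Let $x$ be maximal. By \eqref{eq:chain}, the loops of $\hat Q$ occur only at vertices with $k_t=1$, so they do not enter $\hat\mu$. Let $Q'$ be obtained by deleting them. On $Q'$ the vector $\hat\vv$ is flat and has $\pp(\hat\vv)=0$. If $\Lambda$ is the zero fiber for $(Q',\hat\vv)$, then
\[
\hat\mu^{-1}(0)\cong\C^{2\pp(\vv)}\times\Lambda .
\]
By Lemma \ref{lem:zero}(1), the closed orbits in this scheme are fixed points. So all points of $\cM$ near $x$ have the same type as $x$. The maximal modules therefore form a dense open set on which the type is locally constant. This proves that (2) and (3) are equivalent.

By Lemmas \ref{lem:slice} and \ref{lem:zero}(2), $\cR$ is reduced along the fiber over a maximal $x$ if and only if $x$ is multiplicity-free. So (1) implies (3). Conversely, (3) implies that $\cR$ is generically reduced. Being Cohen--Macaulay, it is then reduced.
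\end{proof}

\begin{corollary}\label{cor:domflat}
If $\vv$ is dominant and flat, then $\mu^{-1}(0)$ is a reduced complete intersection.
\end{corollary}

\begin{proof}
Let $x$ be maximal, and let $Q'$ be as above. A vertex $t$ with $k_t\ge2$ has no loops in $\hat Q$. Hence on $Q'$ we still have $(\hat\vv,\hat\ee_t)=(\vv,\beta_t)\le0$. By Lemma \ref{lem:zero}(3), $x$ is multiplicity-free.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

\subsection{Case of an extended Dynkin quiver}
Until \ref{sub:general}, $Q$ is extended Dynkin and $\vv=n\delta$. Unless $Q$ is the Jordan quiver, we orient it without oriented cycles. Write
\[
G=\GL(\vv),\quad \g=\mathfrak{gl}(\vv),\quad R=R(Q,\vv),\quad M=T^*R,\quad C=\mu^{-1}(0).
\]
The group $\C^\times$ acts on $M$ by scaling. Our aim is the following.

\begin{proposition}\label{prop:affine}
The scheme $C$ is reduced and Cohen--Macaulay, of pure dimension $\dim G+n$.
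\end{proposition}

A simple $\Pi^0$-module has dimension $\ee_i$ or $\delta$ \cite[Theorem 1.2]{CB1}. The quotient $X=\cM^0_0(Q,\delta)$ is the normal surface $\C^2/\Gamma$, and its points other than the origin are simple modules \cite{CBH}.

Let $C^\circ\subset C$ be the set of direct sums of $n$ pairwise non-isomorphic simple modules of dimension $\delta$. Their local quiver consists of $n$ disjoint loops, with a thin dimension vector. By Lemma \ref{lem:slice}, $C^\circ$ is open, is a union of fibers of the quotient map, and is smooth of dimension $\dim G+n$. Any other semisimple module has at most $n-1$ distinct simple summands of dimension $\delta$. Together with \eqref{eq:dim}, this gives
\begin{equation}\label{eq:small}
\dim(C\setminus C^\circ)<\dim G+n,\qquad \dim\bigl((C\setminus C^\circ)\git G\bigr)\le2n-2 .
\end{equation}

Decompose the underlying $Q_0$-graded space as $V^1\oplus\dots\oplus V^n$, with $\dim V^k=\delta$. Let $P=LU\subset G$ be the stabilizer of the associated flag, with $L=\GL(\delta)^n$ and unipotent radical $U$. Let $T=(\C^\times)^n\subset L$ consist of the block scalars, and put $H=TU$. Let $R_P\subset R$ and $M_P\subset M$ be the subspaces preserving the flag. We have $R_P=R_L\oplus R_U$, where $R_L=R(Q,\delta)^n$ is block diagonal and $R_U$ is strictly block triangular.

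Since $(\delta,\ee_i)=0$, we may define
\[
\kappa_i=\sum_{a:j\to i}\delta_j-\delta_i=\delta_i-\sum_{a:i\to j}\delta_j .
\]
Write $\det^{\kappa}$ for the character $\prod_i\det(g_i)^{\kappa_i}$. The $(k,l)$ blocks of $R$ and of $\g$ have the same dimension. The ratio of their determinant characters is $\det^\kappa(V^k)\det^\kappa(V^l)$. Reversing all arrows changes the sign of $\kappa$. Taking the product over $k\le l$, we obtain
\begin{equation}\label{eq:det}
\det R_P=\det\fp\otimes{\det}^{(n+1)\kappa},\quad \det M_P=(\det\fp)^{2},\quad \dim M_P=2\dim\fp .
\end{equation}
Likewise $\dim M=2\dim G$.

Let $\pi:\tilde M=G\times^PM_P\to M$ be the natural projective morphism. Let $\fp_0\subset\fp$ consist of the elements whose $n$ diagonal blocks all have total trace zero. The trace form identifies $\fp_0$ with $(\g/\fh)^*$, and $\mu(M_P)\subset\fp_0$. We use three Koszul complexes of $\mu$, all in nonpositive degrees:
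\begin{itemize}
\item $K$ on $M$, where $\mu$ is a section of the trivial bundle $\g$;
\item $K_{\fp}$ and $K_0$ on $\tilde M$, where $\mu$ is a section of the bundles associated with $\fp$ and $\fp_0$ respectively.
\end{itemize}
Put $\cF=R\pi_*K_0$ and $\mathbb D=R\mathcal Hom(-,\cO_M)[\dim G]$.

\begin{lemma}\label{lem:duality}
\begin{enumerate}
\item The morphism $\tilde C^\circ=\pi^{-1}(C^\circ)\to C^\circ$ is finite \'etale of degree $n!$. For $i\ne0$, the sheaf $H^i(\cF)$ is supported on $C\setminus C^\circ$.
\item There are isomorphisms
\[
\mathbb DK\cong K,\qquad \mathbb D R\pi_*K_{\fp}\cong R\pi_*K_{\fp},\qquad \mathbb D\cF\cong\cF[n].
\]
The first two are $G\times\C^\times$-equivariant up to one and the same character of $\C^\times$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The flags preserved by $x\in C^\circ$ correspond to the orderings of its summands. They have no infinitesimal deformations, because there are no nonzero maps between distinct summands. So the morphism is finite, with reduced fibers of constant length, over a reduced base. It is therefore \'etale. Now
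\[
\dim\tilde C^\circ=\dim G+n=\dim\tilde M-\dim\fp_0,
\]
so $K_0$ resolves $\cO_{\tilde C^\circ}$ near $\tilde C^\circ$. This gives the statement on supports.

(2) The dual of the Koszul complex of a section of a bundle $E$ is that complex tensored with $\det E[-\operatorname{rk}E]$. By \eqref{eq:det},
\[
\omega_{\tilde M/M}\otimes\det\fp\cong\cO_{\tilde M},\qquad \dim\tilde M-\dim M-\dim\fp=-\dim G .
\]
Also $\det\fp_0=\det\fp$. Grothendieck duality for $\pi$ gives the three isomorphisms. As $\mu$ is quadratic, the $\C^\times$-weights in the first two are $2\dim G$ and $2\dim\fp+\dim M-\dim M_P$. These are equal.
\end{proof}

\begin{lemma}\label{lem:trace}
The $\cO_M$-module $\cO_C$ is a direct summand of $H^0(R\pi_*K_{\fp})$.
\end{lemma}

\begin{proof}
The inclusion $\fp\subset\g$ induces $\rho:K\to R\pi_*K_{\fp}$. By Lemma \ref{lem:duality}(2), its dual is a $G\times\C^\times$-equivariant map $\rho':R\pi_*K_{\fp}\to K$. The endomorphism $H^0(\rho'\rho)$ of $H^0(K)=\cO_C$ has degree zero, so it is a scalar. We compute this scalar over the open set $M\setminus(C\setminus C^\circ)$.

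If a section $s$ of a vector bundle on a smooth variety has smooth zero scheme, its Koszul homology is the exterior algebra on $(\operatorname{coker}ds)^*$. For $K$ at $x\in C^\circ$, this cokernel is $\End(x)^*$, of dimension $n$. For $K_{\fp}$ it is $\fp/\fp_0$. The induced map $\fp/\fp_0\to\End(x)^*$ is bijective, since $\End(x)$ is $P$-conjugate to $\operatorname{Lie}T$. Hence $H^{-n}(\rho)\ne0$.

On our open set, all cohomology sheaves of $K$ and $R\pi_*K_{\fp}$ are vector bundles on $C^\circ$, which has codimension $\dim G-n$. Therefore $H^0(\rho')$ is obtained from $H^{-n}(\rho)$ by applying $\mathcal Ext^{\dim G-n}(-,\cO_M)$. This functor is faithful on such bundles, so $H^0(\rho')\ne0$.

Since $\tilde C^\circ\to C^\circ$ is finite \'etale, the map $H^0(\rho'):\pi_*\cO_{\tilde C^\circ}\to\cO_{C^\circ}$ has the form $\phi\mapsto\operatorname{Tr}(u\phi)$ for a unique function $u\ne0$ on $\tilde C^\circ$. By uniqueness, $u$ is $G\times\C^\times$-invariant. Every $G$-orbit in $\tilde C^\circ$ contains a block diagonal point. Restricting to these points, we may regard $u$ as a function on the open subset of $X^n$ formed by tuples of distinct simple modules.

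The complement of this subset has codimension at least two, and $X^n$ is normal. So $u$ extends to a function of degree zero on $X^n$, and is constant. The scalar is $n!\,u\ne0$.
\end{proof}

The main step is the following vanishing theorem, which is proved in \ref{sub:vanishing}.

\begin{proposition}\label{prop:vanishing}
We have $H^i(\cF)=0$ for all $i\ne0$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:affine}]
The trivial subbundle $(\fp/\fp_0)^*\subset\fp^*$ is killed by the Koszul differential. It gives a filtration of $K_{\fp}$ with graded pieces $\Lambda^j\C^n\otimes K_0[j]$, for $0\le j\le n$. By Proposition \ref{prop:vanishing}, it follows that $H^0(R\pi_*K_{\fp})\cong H^0(\cF)\cong\cF$.

Lemma \ref{lem:duality}(2) now shows that $\mathcal Ext^j(\cF,\cO_M)=0$ for $j\ne\dim G-n$. By Lemma \ref{lem:trace}, the same holds for $\cO_C$. So $C$ is Cohen--Macaulay of pure dimension $\dim G+n$. By \eqref{eq:small}, its smooth open subscheme $C^\circ$ is dense. Hence $C$ is reduced.
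\end{proof}

\subsection{Proof of the vanishing theorem}\label{sub:vanishing}
We shall identify $H^i(\cF)$ with the associated graded of a module over a simple algebra. We use two known results.

\smallskip
\noindent\textbf{(I)} Let $f:Y\to S$ be a morphism from a smooth variety of pure dimension $d$ to a vector space. The $D$-module direct image $f_+\omega_Y$ is computed by the complex $\DR(f)=\Omega_Y^{d+\bullet}\otimes f^*D_S$. In degree $-j$, let $F_k\DR(f)$ consist of the terms whose operator has order at most $k-j$. Then
\[
\gr\DR(f)=\omega_Y\otimes\Lambda^{-\bullet}T_Y\otimes\Sym S
\]
is the Koszul complex of $df$. If $f$ is projective, Saito's strictness theorem \cite[5.3.1 and 5.4.3]{Sa} says that
\begin{equation}\label{eq:strict}
H^i(Y,F_k\DR(f))\longrightarrow H^i(Y,\gr_k\DR(f))
\end{equation}
is surjective for all $i$ and $k$.

\smallskip
\noindent\textbf{(II)} Let $D$ be the ring of differential operators on $R(Q,\delta)$. For $\xi\in\g(\delta)$, let $\tilde\xi\in D$ be the vector field by which $\xi$ acts on functions. A vector $\chi\in\C^{Q_0}$ with $\chi\cdot\delta=0$ defines a character of $\g(\delta)$. Put
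\[
A_\chi=D^{G(\delta)}\Big/\Bigl(\sum_\xi(\tilde\xi+\chi(\xi))D\Bigr)^{G(\delta)} .
\]
Using the left ideal gives the same algebra. Since $\delta$ is flat, the Bernstein filtration has $\gr A_\chi=\C[X]$.

For the Jordan quiver, $A_\chi$ is the first Weyl algebra. Otherwise, Holland \cite[Corollary 4.7]{Ho} identifies $A_\chi$ with the corner $e_0\Pi^\zeta e_0$ at an extending vertex. Here $\chi\mapsto\zeta$ is an affine isomorphism onto the hyperplane $\zeta\cdot\delta=1$. This corner is simple if $\zeta\cdot\beta\ne0$ for every root $\beta$ \cite[Theorem 0.4]{CBH}.

So $A_\chi$ is simple for $\chi$ outside a locally finite union of affine hyperplanes. Its center is then $\C$, because it has countable dimension. Hence $A_\chi^{\otimes n}$ is simple as well.

\smallskip
The next estimate is of the kind used by Benoist and Kobayashi \cite{BK}. The positivity of the function $\eta$ in its proof is the ``good or ugly'' condition of gauge theory; see \cite{Na}.

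\begin{lemma}\label{lem:L2}
Let $\chi\in\mathbb Q^{Q_0}$ satisfy $\chi\cdot\delta=0$ and be sufficiently close to $-\kappa$. For every $c>0$, the function $\prod_i|\det l_i|^{2\chi_i}$ is integrable, for the product of Haar and Lebesgue measure, on
\[
\{(l,y)\in G(\delta)\times R(Q,\delta): |y|\le c,\ |l^{-1}y|\le c\}.
\]
\end{lemma}

\begin{proof}
Use the Cartan decomposition $l=k_1e^tk_2$, where $t$ is real diagonal modulo scalars. Let $\alpha$ run over all roots of $G(\delta)$, and let $\gamma$ run over the weights of $R(Q,\delta)$ with multiplicity. The Haar density $\prod_{\alpha>0}\sinh^2\alpha(t)$ is at most $\exp\sum_\alpha|\alpha(t)|$. For fixed $l$, the allowed $y$ have volume at most a constant times $\exp\sum_\gamma(\gamma(t)-|\gamma(t)|)$.

By \eqref{eq:det} with $n=1$, we have $\sum_\gamma\gamma=2\kappa$. So it suffices to integrate $\exp(2(\chi+\kappa)(t)-\eta(t))$ over $t$, where
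\[
\eta(t)=\sum_\gamma|\gamma(t)|-\sum_\alpha|\alpha(t)| .
\]
Let $\ba(s)$ be the dimension vector of the sum of the eigenspaces of $t$ with eigenvalue greater than $s$. Writing each difference of eigenvalues as the length of an interval gives
\[
\eta(t)=-\int_{\mathbb R}(\ba(s),\delta-\ba(s))\,ds=\int_{\mathbb R}(\ba(s),\ba(s))\,ds .
\]
We have $(\ba,\ba)\ge2$ for $0<\ba<\delta$. Hence $\eta(t)$ is at least twice the difference between the largest and smallest eigenvalues of $t$. This difference is a norm modulo scalars, so the integral converges when $\chi+\kappa$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vanishing}]
Fix a rational $\chi$ for which Lemma \ref{lem:L2} holds and $A_\chi$ is simple. Choose $N>0$ with $N\chi$ integral, and put
\[
\hat G=\{(g,z)\in G\times\C^\times: z^N={\det}^{N\chi}(g)\}.
\]
Let $\hat P$ be the preimage of $P$. Since $\chi\cdot\delta=0$, the group $H$ lifts to $\hat P$ with $z=1$. The quotient $\hat L=\hat P/H$ is a finite central cover of $G(\delta)^n$. We also write $\chi$ for the character $z$ of $\hat G$ and of $\hat L$.

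\smallskip
\noindent\emph{Step 1: a correspondence and its completion.}
Let $\hat L$ act on $\Sigma=\hat L\times R_L$ by $l'(l,y)=(l'l,l'y)$. The map $a(l,y)=y$ is equivariant, and the map $b(l,y)=l^{-1}y$ is invariant.

Choose a linearized projective completion $\bar L$ of $\hat L$. Take the closure of the image of $(l,y)\mapsto(l,y,l^{-1}y)$ in $\bar L\times R_L\times R_L$, and resolve its singularities equivariantly. This gives a smooth $\hat L$-variety $\bar\Sigma$ containing $\Sigma$ as a dense open subset, with a projective extension $(a,b):\bar\Sigma\to R_L\times R_L$.

For an $\hat L$-variety $\Sigma'$ with an equivariant map $a$ to $R_L$, put
\[
\Ind\Sigma'=\hat G\times^{\hat P}(R_P\times_{R_L}\Sigma').
\]
Let $\tilde R=\Ind R_L=G\times^PR_P$, and let $Y=\Ind\Sigma\subset\bar Y=\Ind\bar\Sigma$. These varieties are smooth. Denote the projections of $Y$ and $\bar Y$ to $\tilde R$ by $q$. The morphism
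\[
\bar f:\bar Y\to R\times R_L,\qquad [g,y,s]\mapsto(gy,b(s)),
\]
is projective. Let $f$ be its restriction to $Y$.

Right multiplication on the factor $\hat L$ of $\Sigma$ makes $q:Y\to\tilde R$ a principal $\hat L$-bundle. For this action, $f$ is $\hat G\times\hat L$-equivariant. A superscript $\chi$ will denote the $\chi$-eigenspace for this action of $\hat L$.

By \eqref{eq:det}, $\tilde R$ has a nowhere vanishing top form $\nu$ which is semi-invariant under $G$ and under scaling. Let $dl$ be an invariant top form on $\hat L$, and define on $Y$
\[
\sigma=\chi(g)\chi(l)\,dl\wedge q^*\nu .
\]
This form vanishes nowhere and has $\hat L$-weight $\chi$.

We claim that $\sigma$ extends to a regular form on $\bar Y$. Over a translate of the open cell $U^-\subset G/P$, we have $\bar Y\cong U^-\times R_U\times\bar\Sigma$. So it is enough to extend $\chi(l)\,dl\wedge dy$ from $\Sigma$ to $\bar\Sigma$. The maps $a$ and $b$ are bounded on compact subsets of $\bar\Sigma$. By Lemma \ref{lem:L2}, applied to each of the $n$ factors, the form is locally square integrable on $\bar\Sigma$. It therefore has no poles.

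\smallskip
\noindent\emph{Step 2: comparison of Koszul complexes.}
Let $\cT$ be the equivariant vector bundle on $\tilde R$ whose fiber at $[1,y]$ is
\[
(\g\oplus R_U)/\{(\xi,-\xi y):\xi\in\fh\}.
\]
It maps to the trivial bundle $R$ by $(\xi,r)\mapsto\xi y+r$. Let $K_{\cT}=\Lambda^{-\bullet}\cT\otimes\Sym R$ be the resulting Koszul complex.

Regard $K_{\cT}$ as a complex on $\tilde R\times R^*$. The subbundle $R_U\subset\cT$ gives independent linear equations, and they cut out $\tilde M$. On $\tilde M$, the quotient $\cT/R_U=\g/\fh=\fp_0^*$ gives the equations $\mu=0$. Hence
\begin{equation}\label{eq:KT}
H^i(\tilde R,K_{\cT})\cong H^i(\cF)
\end{equation}
as $\C[M]$-modules.

The action of $\g$ and the translations of $y$ by $R_U$ define a map $q^*\cT\to T_{\bar Y}$. It is well defined because $H$ acts trivially on $\bar\Sigma$. Its composite with $d\bar f$ is the above map to $R$, together with the zero map to $R_L$. Multiplication by $\sigma$ therefore gives a morphism of complexes on $\bar Y$,
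\begin{equation}\label{eq:compare}
q^*K_{\cT}\longrightarrow\gr\DR(\bar f).
\end{equation}

We have $Y\cong\hat G\times^HR_P$, and under this isomorphism $b$ is induced by the projection $R_P\to R_L$. So $b:Y\to R_L$ is smooth, with relative tangent bundle $q^*\cT$. Thus, over $Y$, the inclusion of the two-term complex $[q^*\cT\to R]$ into $[T_Y\to R\oplus R_L]$ is a quasi-isomorphism. Taking symmetric powers shows that \eqref{eq:compare} is a quasi-isomorphism over $Y$. Since $q$ is a principal bundle, the composite
\begin{equation}\label{eq:factor}
H^i(\tilde R,K_{\cT})\to H^i(\bar Y,\gr\DR(\bar f))\to H^i(Y,\gr\DR(f))
\end{equation}
is an isomorphism onto the $\chi$-eigenspace.

\smallskip
\noindent\emph{Step 3: degeneration.}
By \eqref{eq:factor}, every class in $H^i(Y,\gr_k\DR(f))^\chi$ extends to $\bar Y$. There it lifts to $F_k$, by (I). Restrict the lift to $Y$ and project it to the $\chi$-eigenspace. This shows that \eqref{eq:strict} is surjective on $\chi$-eigenspaces for $f$, for all $i$ and $k$.

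By the long exact sequence, the maps $H^i(Y,F_{k-1})^\chi\to H^i(Y,F_k)^\chi$ are all injective. So $B^i=H^i(Y,\DR(f))^\chi$ has an exhaustive filtration, bounded below, with
\begin{equation}\label{eq:gr}
\gr B^i\cong H^i(\cF).
\end{equation}
Here we used \eqref{eq:KT}. The isomorphism is $\C[M]$-linear. Up to characters, it is equivariant for $\hat G$ and for the scaling of $R$ and $R_L$.

\smallskip
\noindent\emph{Step 4: growth.}
The space $H^i(Y,\DR(f))$ is an equivariant right $D(R)\otimes D(R_L)$-module. In particular, $\xi\in\operatorname{Lie}\hat L$ acts on it as right multiplication by $-\tilde\xi$. So $B^i$ carries commuting actions of $D(R)$ and $A_\chi^{\otimes n}$.

Suppose that $B^i\ne0$ for some $i\ne0$. Let $B$ be a nonzero $\hat G$-isotypic component of $B^i$. It is a module over $D(R)^G\otimes A_\chi^{\otimes n}$. By \eqref{eq:gr}, $\gr B$ is an isotypic component of a coherent sheaf on $M$, so it is finitely generated over $\C[M]^G$. By Lemma \ref{lem:duality}(1) and \eqref{eq:small}, its support has dimension at most $2n-2$.

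Grade $B$ by the scaling action, giving linear functions weight $1$. Let $B_{\le m}$ be the sum of the weight $e$ parts of $F_kB$ over all $e+2k\le m$. This filtration is compatible with the Bernstein filtrations on $D(R)$ and $D(R_L)$. On $\gr B$, the degree $e+2k$ is compatible with the usual grading of $\C[M]$. Therefore
\begin{equation}\label{eq:growth}
\dim B_{\le m}=O(m^{2n-2}).
\end{equation}

Choose generators $u_1,\dots,u_r$ of $B$ over $D(R)^G$, and consider the map
\[
A_\chi^{\otimes n}\to B^{\oplus r},\qquad \phi\mapsto(u_1\phi,\dots,u_r\phi).
\]
Because the two actions commute, its kernel is the annihilator of $B$. This is a proper two-sided ideal, so it is zero by (II). The map raises filtration degree by a bounded amount. But $\gr A_\chi^{\otimes n}=\C[X^n]$, so the filtration on the source grows like $m^{2n}$. This contradicts \eqref{eq:growth}.

Hence $B^i=0$ for $i\ne0$, and \eqref{eq:gr} completes the proof.
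\end{proof}

\subsection{General quivers}\label{sub:general}
Now let $Q$ and $\vv$ be arbitrary again.

\begin{proof}[Proof of Theorem \ref{thm:B}]
The zero fiber of a dominant vector with connected support is reduced and Cohen--Macaulay. This follows from Lemma \ref{lem:flat}(2), Corollary \ref{cor:domflat} and Proposition \ref{prop:affine}. The zero fiber of an isolated loop-free vertex is a reduced point. For a disconnected quiver, the zero fiber is the product of those of the components.

By Lemma \ref{lem:slice} and \eqref{eq:local}, it therefore suffices to prove the following for every polystable $x=\bigoplus_tx_t^{\oplus k_t}$:
\[
(*)\qquad\text{if $(\vv,\beta_t)>0$, then $t$ is an isolated loop-free vertex of $\hat Q$.}
\]

In case (1), no such $t$ exists.

In case (2), all $\beta_s$ are positive multiples of $\vv$. If $(\vv,\beta_t)>0$, then all the numbers $(\beta_s,\beta_t)$ are positive. So $\hat Q$ is a single vertex without loops.

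In case (3), suppose that $(\vv,\beta_t)>0$. Then $t$ has no loops. Write $y=x_t$, $k=k_t$ and $x=y^{\oplus k}\oplus z$. By \eqref{eq:ext}, the spaces $\Ext^1(y,z)$ and $\Ext^1(z,y)$ have a common dimension $w$, and $(\vv,\beta_t)=2k-w$. We must show that $w=0$.

Choose an extension $0\to z\to x'\to y^{\oplus k}\to0$ whose class, viewed as a map $\C^k\to\Ext^1(y,z)$, has maximal rank. Then $x'$ is semistable and $\dim\Hom(y,x')=\max(0,k-w)$. Dually, some $x''\in\cR$ has $\dim\Hom(x'',y)=\max(0,k-w)$.

Since $\cR$ is irreducible, semicontinuity gives a single module for which both Hom spaces have dimension at most $\max(0,k-w)$. Formula \eqref{eq:ext} then gives
\[
2\max(0,k-w)\ge2k-w .
\]
This is false for $0<w<2k$. So $w=0$, which proves $(*)$.
\end{proof}

By Proposition \ref{prop:BC}, Theorem \ref{thm:C} is now proved as well.

\section{Dynkin Quivers and Examples}\label{sec:Dynkin}

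\subsection{Dynkin quivers with framings}
Let $Q$ be a Dynkin quiver with a framing vector $\dd\ne0$. Let $Q^{\dd}$ be obtained by adding a vertex $\infty$ with $\dd_i$ arrows to each vertex $i$, and put $\vv^{\dd}=\vv+\ee_\infty$. Starting from $\vv$, repeatedly subtract a vector $\ee_i$ for which $(\dd-C_Q\vv)_i<0$. The process stops at a vector $\vv^+\ge0$.

\begin{proposition}\label{prop:Dynkin}
Suppose that $\vv^{\dd}$ is flat. Then the zero fiber for $(Q^{\dd},\vv^{\dd})$ is reduced if and only if $\vv-\vv^+$ is thin.
\end{proposition}

\begin{proof}
If $(\dd-C_Q\vv)_i<0$, then \eqref{eq:ext} shows that $S_i$ is a summand of every semisimple module of dimension $\vv^{\dd}$. So these modules are the sums
\[
y\oplus\bigoplus_iS_i^{\oplus(\vv-\vv^+)_i},
\]
with $y$ semisimple of dimension $\uu=(\vv^+)^{\dd}$. By Theorem \ref{thm:A}, it is enough to show that the general $y$ is simple.

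We may assume $\vv^+\ne0$. Then $\dd\cdot\vv^+\ge(\vv^+,\vv^+)\ge2$, so $\uu$ is dominant at $\infty$ as well as on $Q$. Its support is connected, because a Dynkin quiver has no nonzero dominant vector. Since $\uu_\infty=1$, Lemma \ref{lem:flat} shows that $\uu$ is flat.

A maximal $y$ is the sum of one simple module whose support contains $\infty$ and of vertex simples of $Q$, say of total dimension $\ba$. Thus
\[
\pp(\uu)=\pp(\uu-\ba)=\pp(\uu)+(\uu,\ba)-\tfrac12(\ba,\ba).
\]
This forces $\ba=0$.
\end{proof}

In type $A_{m-1}$, choose integers $r_1,\dots,r_m$ with $r_i-r_{i+1}=(\dd-C_Q\vv)_i$. Zhou \cite[Section 4]{Zh} shows that flatness is equivalent to $r_i-r_j\ge-1$ for all $i<j$.

\begin{corollary}
In type $A$, suppose that $\vv^{\dd}$ is flat. The zero fiber is non-reduced exactly when there are $i<j<k<l$ with $r_i=r_j=r_k-1=r_l-1$.
\end{corollary}

\begin{proof}
Each subtraction of $\ee_s$ exchanges the entries $r_s$ and $r_{s+1}=r_s+1$. The process sorts the sequence into decreasing order. So $(\vv-\vv^+)_s$ is the sum of the $s$ largest entries minus the sum of the first $s$ entries.

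Exchanging one of the first $s$ entries with a later one gains at most $1$. Hence $(\vv-\vv^+)_s\ge2$ if and only if $r_k+r_l\ge r_i+r_j+2$ for some $i<j\le s<k<l$. Under the flatness inequalities, this is the stated pattern.
\end{proof}

\subsection{Sharpness of the hypotheses}\label{sub:examples}
We take $\theta=\lambda=0$ throughout.

\smallskip
\noindent\textbf{(1)} Every positive root of a Dynkin quiver is flat, by Lemma \ref{lem:flat}(1). By Lemma \ref{lem:zero}, its zero fiber is reduced exactly when the root is thin. The smallest non-reduced case is the root $(2;1,1,1)$ of $D_4$.

\smallskip
\noindent\textbf{(2)} Let $Q$ have one arrow $1\to2$ and one loop at $2$, and let $\vv=(2,3)$. This vector is flat by Lemma \ref{lem:flat}(1), and $\pp(\vv)=3$. The sum of $S_1^{\oplus2}$ and three distinct simple modules of dimension $\ee_2$ violates condition (3) of Theorem \ref{thm:A}. So $\C[\mu^{-1}(0)]$ is not reduced, while its ring of $\SL(\vv_1)$-invariants is reduced by Theorem \ref{thm:C}.

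\smallskip
\noindent\textbf{(3)} For $A_2$ with $\vv=(1,2)$, the ideal of $\mu^{-1}(0)$ is $(x_iy_j:1\le i,j\le2)$, which is radical. The only semisimple module is not multiplicity-free. So (1) does not imply (2) in Theorem \ref{thm:A} without flatness.

\smallskip
\noindent\textbf{(4)} For $\tilde D_4$, take $\vv=(2;1,1,1,2)=\delta+\ee_4$. The general semisimple module is the sum of $S_4$ and a simple module of dimension $\delta$, so it is multiplicity-free. Consider the open set on which the map from vertex $4$ to the central vertex is invertible. There the relation at vertex $4$ says that the reverse map is zero. This open set is therefore the product of $\GL_2$ with the non-reduced $D_4$ fiber of example (1). So (2) does not imply (1) without flatness.

\end{document}
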